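\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\setlist[enumerate]{label=\rm{(\roman*)}}

\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\up}{^{\uparrow}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{qu}{Question}
\newtheorem{defn}[thm]{Definition}

\title{Maximal subgroups of spinal groups of prime degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to conjugacy, the maximal subgroups of infinite index of every spinal group whose rooted group is cyclic of prime order $p$. This class contains all \v{S}uni\'c groups, all multi-GGS groups and Grigorchuk's groups of intermediate growth. The torsion groups in it have no such subgroups, which answers a question of Francoeur and Garrido. For $p=2$, every non-torsion group other than the infinite dihedral group has one conjugacy class for each odd prime. For odd $p$ the number of classes is finite, and it can be non-zero.

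With more than one spine, torsion no longer excludes these subgroups: for every prime $p$ we construct a finitely generated branch $p$-group with a non-normal maximal subgroup. This answers a question of Passman.
\end{abstract}

\maketitle

\section{Introduction}

The maximal subgroups of a group are the point stabilizers of its primitive actions. Those of finite index can be found in the finite quotients. Those of infinite index cannot, because they are dense in the profinite topology, and it is often hard to decide whether any exist. We write $\MF$ for the class of groups that have none. By a theorem of Margulis and Soifer \cite{MS}, the finitely generated linear groups in $\MF$ are exactly the virtually solvable ones.

For groups acting on rooted trees, the subject begins with Pervova \cite{Per00,Per05}, who proved that the torsion Grigorchuk groups and the torsion GGS groups are in $\MF$. Her method was extended to torsion multi-GGS groups in \cite{AKT}, to further torsion groups in \cite{KT,GP}, and to non-torsion GGS groups in \cite{FraThesis,FT}. In the opposite direction, Bondarenko \cite{Bon} showed that a finitely generated branch group need not be in $\MF$. Later examples include a torsion group \cite{GP}, groups with uncountably many maximal subgroups \cite{Pet}, and a relative of the Grigorchuk--Erschler group \cite{RT}.

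The work closest to ours is that of Francoeur and Garrido \cite{FG} on the groups $G_{p,f}$ of \v{S}uni\'c \cite{Sunic}. They treated the non-torsion, non-dihedral groups with $p=2$, and proved that their maximal subgroups of infinite index are finitely generated and form one conjugacy class for each odd prime. They left odd $p$ open and asked whether all torsion \v{S}uni\'c groups are in $\MF$; a positive answer is recorded as a conjecture in \cite{GP}.

We settle all these cases, in a much larger class. Fix a prime $p$, the alphabet $X=\FF_p$ and a finite elementary abelian $p$-group $B$, written multiplicatively. Suppose given homomorphisms $\omega_{n,x}\colon B\to\FF_p$, for $n\geq0$ and $x\in X\setminus\{0\}$, such that
\begin{itemize}
\item[(S1)] for each $n$, some $\omega_{n,x}$ is non-zero;
\item[(S2)] for each $b\neq1$, there are infinitely many $n$ such that $\omega_{n,x}(b)\neq0$ for some $x$.
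\end{itemize}
Let $a$ be the automorphism of the tree of words over $X$ that adds $1$ to the first letter. Let $b\in B$ fix the ray $000\cdots$ and act below the vertex $0^nx$ as $a^{\omega_{n,x}(b)}$. We call $G=\langle a,B\rangle$ a \emph{spinal group of degree $p$} (see \cite{BGS}). These groups need not be self-similar, torsion or branch. The case $p=|B|=2$ is the infinite dihedral group, which is in $\MF$.

\begin{defn}\label{def:exc}
For $\beta\in B$ put $\beta_n=\beta^{(-1)^n}$. We call $\beta$ \emph{exceptional} if there are an integer $n_0$, non-trivial subgroups $B_1,\dots,B_r$ generating $B$ and, for each $n\geq n_0$, distinct letters $x_{1,n},\dots,x_{r,n}\in X\setminus\{0\}$, such that for all $j$ and all $n\geq n_0$
\begin{itemize}
\item[(E1)] $\omega_{n,x}(B_j)=0$ whenever $x\neq-x_{j,n}$;
\item[(E2)] $x_{j,n+1}=\omega_{n,x_{j,n}}(\beta_n)$.
\end{itemize}
\end{defn}

For $p=2$ this just says that $\omega_{n,1}(\beta)=1$ for all large $n$, and by (S2) at most one element has this property. Our main result is the following.

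\begin{thm}\label{thm:main}
Let $G$ be a spinal group of degree $p$, other than the infinite dihedral group. Every maximal subgroup of infinite index in $G$ is finitely generated. The conjugacy classes of these subgroups are in bijection with
\begin{enumerate}
\item the pairs $(\beta,q)$ with $\beta$ exceptional and $q$ an odd prime, if $p=2$;
\item the exceptional elements, if $p$ is odd.
\end{enumerate}
\end{thm}

Explicit representatives are described in Sections \ref{sec:prelim} and \ref{sec:class}. The definition of exceptional elements is easy to test.

\begin{cor}\label{cor:main}\hfill
\begin{enumerate}
\item Every torsion spinal group of prime degree is in $\MF$. For $p=2$ and $|B|>2$, a spinal group is in $\MF$ if and only if it is torsion.
\item The \v{S}uni\'c group $G_{p,f}$ has a maximal subgroup of infinite index if and only if $p=2$, $\deg f\geq2$ and $f(1)=0$.
\item Every multi-GGS group of odd prime degree is in $\MF$.
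\item For each odd $p$, there is a self-similar spinal branch group of degree $p$ with exactly one conjugacy class of maximal subgroups of infinite index.
\end{enumerate}
\end{cor}

Item (i) answers the question of \cite{FG}. Together with the theorem, it also covers the uncountably many non-torsion groups of intermediate growth of \cite{Gri84}. Item (iii) confirms a speculation in \cite{AKT}. We know of no earlier branch group with the property in (iv).

Like our predecessors, we project a dense subgroup to deep vertices of the tree. The difference is that we do not shorten its elements one at a time. We lift the subgroup to the free product $\langle a\rangle*B$ and follow its core graph, in the sense of Stallings \cite{Sta} and Serre \cite{Serre}. Projecting cannot increase the number of edges of this graph. Once the size has stabilized, a transfer argument in homology forces the graph to be a tree, and only a few trees can occur.

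The same point of view suggests examples with several spines. Passman asked whether every maximal subgroup of a finitely generated residually finite $p$-group is normal \cite[Problem 18.81]{Kou}. The problem is discussed in \cite{GP}, and to our knowledge it has remained open.

\begin{thm}\label{thm:passman}
For every prime $p$ there is a finitely generated branch $p$-group with a maximal subgroup that is not normal and has infinite index. For $p=2$ it can be taken to act on the binary tree and to be generated by three involutions.
\end{thm}

Branch groups are residually finite, so Passman's question has a negative answer. The theorem also shows that Corollary \ref{cor:main}(i) fails as soon as two spines are allowed. We do not obtain a classification for several spines, and in particular we leave the following open.

\begin{qu}
Are the non-torsion groups of the family studied in \cite{KT} all in $\MF$?
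\end{qu}

Section \ref{sec:prelim} fixes notation and introduces the candidate maximal subgroups. Section \ref{sec:proj} shows that the problem is unchanged by passing to a deeper level of the tree. Section \ref{sec:core} contains the analysis of core graphs. In Section \ref{sec:standard} we study the candidates as groups of tree automorphisms, and in Section \ref{sec:class} we prove Theorem \ref{thm:main} and its corollary. Theorem \ref{thm:passman} is proved in Section \ref{sec:passman}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Automorphisms of rooted trees}
Let $T$ be the tree of finite words over $X$. Groups act on the right, $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. We write $L'$ and $\gamma_t(L)$ for the derived subgroup and the lower central series of a group $L$.

The \emph{section} $g|_v$ of $g\in\Aut T$ is defined by $(vw)g=(vg)(w\,g|_v)$, so that $(gh)|_v=g|_v\,h|_{vg}$. The pointwise stabilizer in $H$ of level $l$ is $\St_H(l)$. If $g$ fixes the first level, then
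\begin{equation}\label{eq:conj}
(g^u)|_{xu}=(g|_x)^{u|_x}\qquad(x\in X),
\end{equation}
and for $p=2$ we write $g=(g|_0,g|_1)$. The \emph{projection} of $H$ at $v$ is the group $H_v=\{h|_v : h\in H,\ vh=v\}$.

We denote by $L^{X^l}$ the group of automorphisms that fix level $l$ and have all their sections at that level in $L$. An automorphism is \emph{rigid at $v$} if it fixes every vertex outside the subtree below $v$. A level-transitive group is \emph{branch} if, for every $l$, its elements that are rigid at vertices of level $l$ generate a subgroup of finite index.

\emph{Dense} always refers to the profinite topology. We use freely that a finitely generated virtually nilpotent group is finitely presented and residually finite, that its subgroups are finitely generated, and that none of its proper subgroups is dense.

\subsection{Spinal groups}
Let $A=\langle a\rangle$ be cyclic of order $p$ and let $\Gamma_n$, for $n\geq0$, be copies of $A*B$. We let $\Gamma_n$ act on $X$, with sections in $\Gamma_{n+1}$, by
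\[
xa=x+1,\quad a|_x=1,\qquad xb=x,\quad b|_0=b,\quad b|_x=a^{\omega_{n,x}(b)}\ \ (x\neq0)
\]
for $b\in B$. This defines a homomorphism $\Gamma_n\to\Gamma_{n+1}\wr A$ and, by iteration, an action of $\Gamma_n$ on $T$. Let $G_n$ be the image of $\Gamma_n$ in $\Aut T$, so that $G=G_0$. Images of subgroups of $\Gamma_n$ in $G_n$ are denoted by a bar.

Sections and projections taken in $\Gamma_n$ lie in the free products $\Gamma_{n+l}$. By (S1), the projection of $\Gamma_n$ at any vertex of level $l$ is $\Gamma_{n+l}$, and the action is level-transitive. By (S2), $B$ embeds in every $G_n$. Until Section \ref{sec:passman} we exclude the case $p=|B|=2$. For $p=2$ we abbreviate $\omega_{n,1}$ to $\omega_n$.

After relabelling the alphabet, the \v{S}uni\'c group $G_{p,f}$ is the case in which $\omega_{n,1}=\omega\circ\rho^n$ and all other $\omega_{n,x}$ vanish. Here $\omega\colon B\to\FF_p$ is a homomorphism and $\rho$ is an automorphism of $B$ whose minimal and characteristic polynomial is $f$. The multi-GGS groups are those for which $\omega_{n,x}$ does not depend on $n$. The groups of intermediate growth in \cite{Gri84} are those with $p=2$ and $|B|=4$.

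\begin{lem}\label{lem:kernel}
If $g\in\Gamma_n$ acts trivially on $T$, then for large $l$ all its sections at level $l$ are trivial in $\Gamma_{n+l}$. Consequently:
\begin{enumerate}
\item $G_n/G_n'\cong A\times B$;
\item if $H,K\leq\Gamma_n$, with $H$ finitely generated and $\bar H\leq\bar K$, then $H_v\leq K_v$ for all sufficiently long $v$.
\end{enumerate}
\end{lem}
\begin{proof}
Each $B$-syllable in the normal form of $g$ contributes an element of $B$ to just one first-level section, and consecutive $B$-syllables do so to different sections. Hence all deep sections have the form $a^iba^j$. Such an element acts trivially only if it is trivial.

The image of $g$ in $A$ is its action on $X$, and its image in $B$ is the product of the images of its sections at any level. This gives (i). For (ii), choose for each generator of $H$ an element of $K$ with the same action on $T$. At deep levels the two have the same sections, and then so do corresponding words in them.
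\end{proof}

We call a subgroup of $\Gamma_n$ or $G_n$ \emph{$p$-dense} if it maps onto $A\times B$, or equivalently onto every finite quotient of $p$-power order. Such a subgroup is level-transitive, so its projections at a given level are conjugate. Projections of dense subgroups are dense. Projections of $p$-dense subgroups are $p$-dense, because the elements of $\St(1)$ with all sections in the derived subgroup form a normal subgroup of $p$-power index.

The next two observations go back to Grigorchuk \cite{Gri00,Gri84}.

\begin{lem}\label{lem:comm}
Let $N\trianglelefteq G_n$ and suppose that $g\in N$ moves $v\in X^l$. If $r\in G_n$ is rigid at $v$ and $s\in\St_{G_n}(l)$ satisfies $s|_{vg}=1$, then $[r,s]\in N$. In particular, if $L\trianglelefteq G_{n+l}$ and $L^{X^l}\leq G_n$, then $(L')^{X^l}\leq N$.
\end{lem}
\begin{proof}
We have $[[r^{-1},g],s]=[r,s]$. For the last claim, take $s$ rigid at $v$ and use level-transitivity.
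\end{proof}

\begin{lem}\label{lem:order}
Let $p=2$ and $d\in B$. If $\omega_m(d)=0$ for some $m\geq n$, then the order of $ad$ in $G_n$ is a power of $2$.
\end{lem}
\begin{proof}
We have $(ad)^2=(a^{\omega_n(d)}d,\,da^{\omega_n(d)})$. Induct on $m-n$.
\end{proof}

\subsection{Standard subgroups}
Fix a value of $n_0$ that serves for all exceptional elements.

\begin{lem}\label{lem:exc}
Let $\beta$ be exceptional and $n\geq n_0$. The set $I_n=\{x_{1,n},\dots,x_{r,n}\}$ equals both $-I_n$ and $\{x:\omega_{n,x}\neq0\}$. We have $B=B_1\times\dots\times B_r$, and $\omega_{n,-x_{j,n}}$ does not vanish on the $B_j$-component of $\beta$. Up to numbering, the $B_j$ and the $x_{j,n}$ are determined by $\beta$.
\end{lem}
\begin{proof}
By (E2) and (E1), $I_n\subseteq\{x:\omega_{n,x}(\beta)\neq0\}\subseteq\{x:\omega_{n,x}\neq0\}\subseteq-I_n$, so these sets coincide. This determines $I_{n_0}$, and then (E2) determines all the $x_{j,n}$. By (S2), the largest subgroups satisfying (E1) for these letters generate their direct product, so they are the $B_j$. Finally, $\omega_{n,-x_{j,n}}$ is non-zero on $\beta$ and vanishes on $B_i$ for $i\neq j$.
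\end{proof}

\begin{defn}
A pair $(\beta,k)$ is \emph{admissible} if $\beta$ is exceptional, $k\geq1$ is an integer, and $k=1$ when $p$ is odd. For $n\geq n_0$, its \emph{standard subgroup} is
\[
S_n(\beta,k)=\langle a,\,B_1^{u_{1,n}},\dots,B_r^{u_{r,n}}\rangle\leq\Gamma_n,\qquad u_{j,n}=(a^{x_{j,n}}\beta_n)^k.
\]
\end{defn}

For $p=2$ this is a conjugate of $\langle(a\beta)^{2k+1},B\rangle$, the subgroup called $H(2k+1)$ in \cite{FG}. Standard subgroups are clearly $p$-dense.

Put $c_n=u_{j,n}|_{-x_{j,n}}$. For odd $p$ we have $c_n=\beta_n$ and $u_{j,n}|_0=a^{x_{j,n+1}}$. For $p=2$ we have $c_n=\beta a\beta\cdots$ and $u_{1,n}|_0=a\beta a\cdots$, with $k$ letters each. In both cases $u_{j,n}|_0=u_{j,n+1}c_n$. So by \eqref{eq:conj}, for $b\in B_j$ and $x=x_{j,n}$, the only possibly non-trivial first-level sections of $b^{u_{j,n}}$ are
\begin{equation}\label{eq:sections}
(b^{u_{j,n+1}})^{c_n}\ \text{ at }kx,\qquad (a^{\omega_{n,-x}(b)})^{c_n}\ \text{ at }(k-1)x.
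\end{equation}

\begin{lem}\label{lem:standard}
Let $(\beta,k)$ and $(\beta',k')$ be admissible.
\begin{enumerate}
\item $S_n(\beta,k)\neq\Gamma_n$, and its first-level projections equal $S_{n+1}(\beta,k)^{c_n}$.
\item If $S_n(\beta,k)\leq S_n(\beta',k')^g$, then $g\in S_n(\beta',k')$, $\beta=\beta'$ and $2k'+1$ divides $2k+1$.
\item If $2k'+1$ divides $2k+1$, then $S_n(\beta,k)\leq S_n(\beta,k')$.
\end{enumerate}
\end{lem}
\begin{proof}
Normal forms show that $S_n(\beta,k)$ is the free product of $A$ and the $B_j^{u_{j,n}}$, and that it meets $B$ trivially. They also show that its non-trivial elements begin with a power of $a$ or with $\beta_n^{-1}$. Since $a\in S_n(\beta,k)$, the rest of (i) follows from \eqref{eq:sections}.

In (ii), the finite subgroup $A^{g^{-1}}$ of $S_n(\beta',k')$ is conjugate in that group into a free factor, which must be $A$. As $A$ is self-normalizing in $\Gamma_n$, we get $g\in S_n(\beta',k')$. Comparing first syllables gives $\beta=\beta'$.

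The remaining claims are vacuous for odd $p$. For $p=2$, the retraction $b\mapsto\beta^{\omega_n(b)}$ of $\Gamma_n$ onto the infinite dihedral group $\langle a,\beta\rangle$ sends $S_n(\beta,k)$ to its subgroup $\langle a,(a\beta)^{2k+1}\rangle$. This has index $2k+1$ in $\langle a,\beta\rangle$, which completes (ii). In (iii), $(a\beta)^{k-k'}$ is a power of $(a\beta)^{2k'+1}\in S_n(\beta,k')$.
\end{proof}

\section{Projections of dense subgroups}\label{sec:proj}

The results of this section are versions of a principle due to Pervova, which was developed in \cite[Section 6]{FG} and \cite{Fra20}. We give direct proofs, as they avoid any assumption of branching. We start with a known fact on subdirect products (see \cite{BHMS}).

\begin{lem}\label{lem:subdirect}
Let $Y$ be a finite set with $t+1\geq2$ elements and let $D\leq L^Y$. Suppose that the image of $D$ in each pair of coordinates has finite index in $L\times L$. Then $L$ has a normal subgroup $U$ of finite index such that all these images contain $U\times U$, and $\gamma_t(U)^Y\leq D$.
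\end{lem}
\begin{proof}
The existence of $U$ is clear. Write $Y=\{y,y_1,\dots,y_t\}$. Given $u_1,\dots,u_t\in U$, choose $d_i\in D$ with coordinates $u_i$ at $y$ and $1$ at $y_i$. Then $[d_1,\dots,d_t]$ has coordinate $[u_1,\dots,u_t]$ at $y$ and is trivial elsewhere.
\end{proof}

\begin{lem}\label{lem:pairs}
For distinct $v,v'\in X^l$, the image of $\St_{G_n}(l)$ under $g\mapsto(g|_v,g|_{v'})$ has finite index in $G_{n+l}\times G_{n+l}$.
\end{lem}
\begin{proof}
Projections of finite index subgroups have finite index. Passing to the longest common prefix of $v$ and $v'$, we may therefore assume that $l=1$, and also that $(v,v')=(0,i)$. The image is subdirect, so by Goursat's lemma it has the form $\{(g,g'):\pi(g)=\pi'(g')\}$ for two surjections $\pi,\pi'\colon G_{n+1}\to Q$. Its index is $|Q|$. Since $\pi(b)=\pi'(a)^{\omega_{n,i}(b)}$ for $b\in B$, we have $Q=\langle\pi(a),\pi'(a)\rangle$.

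Let $p$ be odd and choose $b,x$ with $\omega_{n,x}(b)\neq0$. One of the pairs $(x,x+i)$ and $(x-i,x)$ avoids $0$. So some conjugate of $b$ by a power of $a$ is sent to a non-trivial element of $A\times A$, and $Q$ is cyclic of order at most $p$.

Let $p=2$. Then $\pi$ kills $\ker\omega_n$, so $Q=\langle\pi(a),\pi(d)\rangle$ for any $d\notin\ker\omega_n$. As $|B|>2$, (S2) gives $m>n$ with $\omega_m\neq\omega_n$, and we can choose $d\in\ker\omega_m$. By Lemma \ref{lem:order}, $Q$ is finite.
\end{proof}

\begin{prop}\label{prop:proper}\hfill
\begin{enumerate}
\item Every proper quotient of $G_n$ is virtually nilpotent.
\item If $H\leq G_n$ is dense and $H_v=G_{n+|v|}$ for some $v$, then $H=G_n$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Suppose that $N\trianglelefteq G_n$ moves a vertex of level $l$, and apply Lemma \ref{lem:subdirect} to $\St_{G_n}(l)$. Lemma \ref{lem:comm} gives $\gamma_{t+1}(U)^{X^l}\leq N$. So the finite index subgroup $G_n\cap U^{X^l}$ is nilpotent modulo $N$.

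(ii) By induction we may assume that $|v|=1$. Then $\St_H(1)$ is subdirect in $G_{n+1}^X$, and its image in two coordinates is a fibre product over a quotient $Q$ of $G_{n+1}$. For each finite quotient $Q_1$ of $Q$, the fibre product over $Q_1$ has index $|Q_1|$. By density it contains the image of $\St_{G_n}(1)$, so Lemma \ref{lem:pairs} bounds $|Q_1|$. By (i), $Q$ is residually finite, hence finite.

Now Lemma \ref{lem:subdirect} shows that $H$ contains a subgroup $\gamma_t(U)^X$. This is normal in $G_n$, with virtually nilpotent quotient. As $H$ is dense, $H=G_n$.
\end{proof}

For $P\leq G_{n+1}$, define
\[
P\up=\{g\in G_n : g|_x\in P\text{ for all }x\in X\}.
\]
This is a subgroup containing $a$. Note that any subgroup $H\leq G_n$ containing $a$ lies in $(H_0)\up$.

\begin{prop}\label{prop:bijection}
The maps $M\mapsto M_0$ and $P\mapsto P\up$ induce mutually inverse bijections between the conjugacy classes of maximal subgroups of infinite index of $G_n$ and those of $G_{n+1}$. If such a subgroup $P$ is finitely generated, then so is $P\up$.
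\end{prop}
\begin{proof}
A maximal subgroup has infinite index if and only if it is dense. By Lemmas \ref{lem:subdirect} and \ref{lem:pairs}, there is $R\trianglelefteq G_{n+1}$ with $G_{n+1}/R$ virtually nilpotent and $R^X\leq G_n$.

Let $P\leq G_{n+1}$ be dense. Then $PR=G_{n+1}$, so multiplication by elements of $R^X$ moves any sections of an element of $G_n$ into $P$ without changing the others. Hence $(P\up)_0=P$. Every finite index normal subgroup of $G_n$ contains $R_1^X$ for some $R_1\trianglelefteq G_{n+1}$ of finite index in $R$. The same argument with $R_1$ shows that $P\up$ is dense. Every conjugate of $P$ has the form $P^r$ with $r\in R$, and $(P^r)\up$ is the conjugate of $P\up$ by $(r,\dots,r)$.

Next let $H\leq G_n$ be dense. For $x\in X$ choose $t_x\in H$ with $0t_x=x$, and write $t_x|_0\in H_0r_x$ with $r_x\in R$. Let $r\in R^X$ have sections $r_x$. If $h\in H$ and $xh=y$, then $t_xht_y^{-1}$ fixes $0$, so $r_x\,h|_x\,r_y^{-1}\in H_0$. Thus $rHr^{-1}\leq(H_0)\up$.

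If $M<G_n$ is maximal and dense, then $M_0$ is dense, and proper by Proposition \ref{prop:proper}. So $M$ is conjugate to $(M_0)\up$. If $M_0\leq P<G_{n+1}$, then $(M_0)\up\leq P\up<G_n$, which forces $P=M_0$. Hence $M_0$ is maximal. Conversely, let $P<G_{n+1}$ be maximal and dense, and let $M$ be a maximal subgroup containing $P\up$. Then $M$ is dense and $P\leq M_0\neq G_{n+1}$. So $M_0=P$ and $M=P\up$.

Finally, suppose that $P$ is finitely generated. As $P/(P\cap R)\cong G_{n+1}/R$ is finitely presented, $P\cap R$ is the normal closure in $P$ of a finite set. The group $D=\St_{P\up}(1)$ is subdirect in $P^X$, so $(P\cap R)^X$ lies in a finitely generated subgroup of $D$. The quotient $D/(P\cap R)^X$ embeds in $(G_{n+1}/R)^X$, so it is finitely generated too. Hence $D$ and $P\up$ are finitely generated.
\end{proof}

\section{Core graphs}\label{sec:core}

This section takes place in the free products. Its purpose is to prove the following.

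\begin{thm}\label{thm:core}
Let $H\leq\Gamma_n$ be finitely generated and $p$-dense. For all sufficiently long $v$, with $m=n+|v|$, the projection $H_v$ is either $\Gamma_m$ or a conjugate of a standard subgroup $S_m(\beta,k)$.
\end{thm}

It suffices to follow the projections along the ray $000\cdots$. We look at one step at a time. Write $H\leq\Gamma_m$ for the current projection, $H^*=H_0\leq\Gamma_{m+1}$ for the next one, and $\omega_x$ for $\omega_{m,x}$. Both subgroups are finitely generated and $p$-dense. Objects attached to $H^*$ carry a star.

\subsection{The core and its size}
The Bass--Serre tree $\mathcal T$ of $A*B$ has the elements $g$ of $A*B$ as edges, with $g$ joining $gA$ to $gB$. The graph $H\backslash\mathcal T$ has edge set $\Omega=H\backslash\Gamma_m$. Its \emph{$A$-vertices} and \emph{$B$-vertices} are the orbits of $A$ and $B$ on $\Omega$. The \emph{group} of a vertex is the stabilizer, in $A$ or $B$, of any of its edges. An $A$-vertex with non-trivial group has a single edge, and we call it a \emph{root}.

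Being $p$-dense, $H$ fixes no vertex of $\mathcal T$, so it has a unique minimal invariant subtree. The image of this subtree in $H\backslash\mathcal T$ is a finite connected graph $C$, the \emph{core}, with edge set $E\subseteq\Omega$. We recall three standard facts (see \cite{Serre}), using that $H$ acts freely on edges.
\begin{itemize}
\item Every vertex with non-trivial group lies in $C$.
\item Every vertex of degree one in $C$ has non-trivial group.
\item If $C$ is a tree, then $H$ is generated by the stabilizers of the vertices of a lift of $C$ to $\mathcal T$.
\end{itemize}

Define $F\colon\Omega\times X\to\Omega^*$ by $F(e,x)=H^*g|_0$, where $g$ is any element of the coset $e$ with $0g=x$. This is well defined and satisfies $F(eg,xg)=F(e,x)\,g|_x$. With $f(e)=F(e,0)$ we obtain, for $b\in B$,
\begin{equation}\label{eq:F}
\begin{gathered}
F(ea,x+1)=F(e,x),\qquad f(eb)=f(e)b,\\
F(eb,x)=F(e,x)\,a^{\omega_x(b)}\quad(x\neq0).
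\end{gathered}
\end{equation}

\begin{lem}\label{lem:edges}
We have $E^*\subseteq f(E)$.
\end{lem}
\begin{proof}
Choose $g$ with $Hg\in E$ and $0g=0$, and let $h\in\St_H(1)$. The geodesic from $g$ to $hg$ gives $hg=gs_1\cdots s_l$ with $s_i\in A\cup B$ and $e_i:=Hgs_1\cdots s_i\in E$. Put $x_i=0s_1\cdots s_i$ and $t_i=s_i|_{x_{i-1}}$. Then
\[
h|_0\,g|_0=g|_0\,t_1\cdots t_l,\qquad H^*g|_0\,t_1\cdots t_i=F(e_i,x_i),\qquad x_0=x_l=0.
\]
If $x_i\neq0$, then $t_i$ and $t_{i+1}$ both lie in $A$. Skipping these indices gives a path in $\mathcal T$ from $g|_0$ to $h|_0\,g|_0$ whose edges all lie over $f(E)$. So the component of the preimage of $f(E)$ that contains $g|_0$ is an $H^*$-invariant subtree.
\end{proof}

By Lemma \ref{lem:edges} and \eqref{eq:F}, neither $|E|$ nor $|EB|$ increases from one level to the next. We pass to levels where both are constant. Then $f$ is a $B$-equivariant bijection $EB\to E^*B$ that maps $E$ onto $E^*$. We use it to identify the edges and the $B$-vertices of successive cores. This preserves the degrees and the groups of $B$-vertices.

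Let $\tilde C$ be the graph with edge set $E\times X$ whose vertices are the $A$-orbits and $B$-orbits of these edges in $\Omega\times X$. It is the quotient of the minimal subtree by $\St_H(1)$, so it is connected. A root of $C$ has one lift to $\tilde C$. Every other vertex has $p$ lifts, and those of a $B$-vertex $w$ are denoted $(w,x)$.

We say that the edges $(e,0)$ and the $B$-vertices $(w,0)$ \emph{survive}. Let $C'$ be obtained from $\tilde C$ by contracting all other edges. By \eqref{eq:F}, there is a graph morphism $C'\to C^*$ that sends $(e,0)$ to $f(e)$ and the class of $(e,x)A$ to $F(e,x)A$. It is bijective on edges and on $B$-vertices, and surjective on $A$-vertices.

For a finite connected bipartite graph, let $Z(\cdot)$ be the space of $\FF_p$-valued functions on its edges that sum to zero at every vertex. Its dimension is the number of edges, minus the number of vertices, plus one. If $z\in Z(C)$, then $(e,x)\mapsto z(e)$ lies in $Z(\tilde C)$. Restriction to the surviving edges maps $Z(\tilde C)$ to $Z(C')$. Hence, as subspaces of $\FF_p^E$,
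\[
Z(C)\subseteq Z(C')\subseteq Z(C^*).
\]
We pass to levels where these spaces no longer grow. Counting dimensions, we find that $C'=C^*$ and that the number of $A$-vertices is constant. Moreover,
\begin{equation}\label{eq:restrict}
\text{restriction to the surviving edges maps $Z(\tilde C)$ into $Z(C)$.}
\end{equation}

\subsection{The core is eventually a tree}

\begin{lem}\label{lem:root}
The core $C^*$ has a root.
\end{lem}
\begin{proof}
Otherwise $A$ acts freely on $\Omega^*$, and there is $\pi\colon\Omega^*\to\FF_p$ with $\pi(ea)=\pi(e)+1$. For $e\in\Omega$ and $b\in B$ put
\[
\sigma(e)=\sum_{x\in X}\pi(F(e,x)),\qquad\psi(e)=\sigma(e)-\pi(f(e)),\qquad\bar\omega(b)=\sum_{x\neq0}\omega_x(b).
\]
By \eqref{eq:F}, $\sigma(ea)=\sigma(e)$ and $\psi(eb)=\psi(e)+\bar\omega(b)$. Let $\chi\colon\Gamma_{m+1}\to\FF_p$ be the homomorphism with $\chi(a)=1$ and $\chi(b)=-\bar\omega(b)$.

Any $h\in H^*$ is conjugate to a product $a^{i_1}b_1\cdots a^{i_l}b_l$ read along a closed path in $C^*$. That is, there are $e_j,e_j'\in E$ with $f(e_j)a^{i_j}=f(e_j')$ and $e_j'b_j=e_{j+1}$, the indices being taken modulo $l$. The function $z=\sum_j(\mathbf 1_{e_j'}-\mathbf 1_{e_j})$ lies in $Z(C^*)=Z(C)$, and
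\[
\chi(h)=\sum_j\bigl(\pi(f(e_j'))-\pi(f(e_j))\bigr)-\sum_j\bigl(\psi(e_{j+1})-\psi(e_j')\bigr)=\sum_{e\in E}z(e)\sigma(e).
\]
The last sum is zero, because $\sigma$ is constant on the edges at each $A$-vertex of $C$. So $H^*\leq\ker\chi$, contrary to $p$-density.
\end{proof}

Moving down one more level, we may assume that all cores have a root.

\begin{lem}\label{lem:tree}
The core $C$ is a tree with exactly one root. The graph $\tilde C$ consists of $p$ copies of $C$, joined at the lift of the root.
\end{lem}
\begin{proof}
Let $e$ be the edge at a root and $w$ its other end. Let $C^-$ be the connected graph obtained by deleting this root and $e$.

Suppose that two lifts of $w$ are joined by a path over $C^-$. Translation of $X$ is an automorphism of $\tilde C$, so we may assume that one of them is $(w,0)$. Closing the path through the lift of the root gives a circuit that contains $(e,0)$. By \eqref{eq:restrict}, some element of $Z(C)$ is non-zero on $e$. This is impossible, as the root has degree one.

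So the preimage of $C^-$ has at least $p$ components. Each maps onto $C^-$, so there are exactly $p$ and each is a copy of $C^-$. In particular, $C^-$ contains no root.

A circuit in $C^-$ would pass through an $A$-vertex along two edges $e'$ and $e'a^i$, with $i\neq0$. Its lift through $(e',0)$ contains $(e'a^i,i)$, which does not survive. The restriction of this lift to the surviving edges has non-zero sum at $e'A$, contradicting \eqref{eq:restrict}.
\end{proof}

We call these $p$ copies of $C$ the \emph{legs}. By a \emph{leaf} we mean a $B$-vertex of degree one. In each leg, at most one of the edges at a given $A$-vertex survives. Since $H$ is $p$-dense and $C$ is a tree, the groups of the $B$-vertices generate $B$.

Let $k+1$ be the number of $A$-vertices. If $k=0$, then $C$ is a single edge with vertex groups $A$ and $B$, so $H=\Gamma_m$. From now on, let $k\geq1$. Call an $A$-vertex \emph{terminal} if it is not the root and all its neighbours away from the root are leaves.

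\begin{lem}\label{lem:shape}
The core consists of a path $y_0,w_1,y_1,\dots,w_k,y_k$, starting at the root $y_0$, together with leaves attached to some of the $A$-vertices $y_1,\dots,y_k$. Let $e_j$ be the edge from $w_j$ to $y_{j-1}$ and $e_j'$ the edge from $w_j$ to $y_j$. Then:
\begin{enumerate}
\item the edge at the root of $C^*$ is $f(e_k')$;
\item if $b$ lies in the group of a $B$-vertex $w$ and $\omega_x(b)\neq0$, then $w$ is a leaf attached to $y_k$ by the edge $e_k'a^x$;
\item the $w_j$ have trivial groups, and each leaf is attached to the terminal vertex at infinitely many levels.
\end{enumerate}
\end{lem}
\begin{proof}
Let $y$ be terminal and let $e$ be its edge towards the root. The other edges at the vertex $(e,0)A$ of $\tilde C$ have the form $(ea^x,x)$ with $x\neq0$, and they lead to non-surviving lifts of leaves. Contracting them gives an $A$-vertex of degree one in $C^*$, which must be the root. Hence $C$ has only one terminal vertex. Every $A$-vertex lies between the root and a terminal vertex, so $C$ has the stated shape and (i) holds.

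In (ii), let $e$ be an edge at $w$. Then $F(e,x)=F(eb,x)=F(e,x)a^{\omega_x(b)}$. So $(w,x)$ is contracted to the root of $C^*$, which we have just described. Item (iii) follows from (ii) and (S2), since degrees and groups of $B$-vertices do not change and leaves have non-trivial groups.
\end{proof}

\subsection{Identifying the tree}

\begin{proof}[Proof of Theorem \ref{thm:core}]
Write $e_j'=e_jb_j$ with $b_j\in B$. From one level to the next, the degree two vertices may be renumbered and their two edges exchanged. So the elements $b_j$ change only by permutation and inversion. When describing $H$ up to conjugacy, we may take $e_1$ to be the coset $H$.

\medskip\noindent\emph{The case $p=2$.}
Every $A$-vertex has degree at most two. So $C$ is a path with a single leaf, whose group is $B$. By \eqref{eq:F},
\[
f(e_j'a)=F(e_j',1)=F(e_j,1)\,a^{\omega_m(b_j)}=f(e_ja)\,a^{\omega_m(b_j)}.
\]
The edges $e_ja$ and $e_j'a$ are distinct and belong to $E$, on which $f$ is injective. Hence $\omega_m(b_j)=1$. This holds at all large levels, so each $b_j$ is the unique exceptional element $\beta$. The edge at the leaf is $H(\beta a)^k$, and so $H=\langle a,B^{(a\beta)^k}\rangle=S_m(\beta,k)$.

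\medskip\noindent\emph{The case $p$ odd and $k\geq2$.}
We show that this cannot occur. The root of $C^*$ lies just beyond $(w_k,0)$. The vertex $(w_{k-1},0)$ lies in a different leg $L$, and no surviving lift of any $w_j$ lies beyond it in $L$. So the $A$-vertex of $C^*$ just beyond $(w_{k-1},0)$ is the terminal one.

The leaves attached to it are those leaves at $y_{k-1}$ or $y_k$ whose surviving lift is in $L$. There are none at $y_{k-1}$, because $(e_{k-1}',0)$ already lies in $L$, and there is at most one at $y_k$. Thus the set of leaves attached to the terminal vertex can only shrink, and after one step it has at most one element.

By Lemma \ref{lem:shape}(iii), there is therefore only one leaf. Its group is $B$, it is attached to $y_k$, say by $e_k'a^i$, and its surviving lift is in $L$. By Lemma \ref{lem:shape}(ii), $\omega_x=0$ for $x\neq i$. In particular $\omega_{-i}=0$, as $p$ is odd. The leg $L$ contains $(e_k'a^i,0)$, hence $(e_k',-i)$ and $(e_k,-i)$. The last of these shares its $A$-vertex with $(e_{k-1}',0)$. So \eqref{eq:F} gives
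\[
f(e_k'a^i)=F(e_k',-i)=F(e_k,-i)=f(e_{k-1}'),
\]
contradicting the injectivity of $f$.

\medskip\noindent\emph{The case $p$ odd and $k=1$.}
Let the leaves have groups $B_1,\dots,B_r$ and edges $e_1'a^{-x_{j,m}}$. The $B_j$ are non-trivial and generate $B$, and the letters $x_{j,m}$ are distinct and non-zero. Lemma \ref{lem:shape}(ii) gives (E1).

Put $\beta_m=b_1^{-1}$. By Lemma \ref{lem:shape}(i), $e_1$ and $e_1'$ exchange roles at the next level, so $\beta_{m+1}=\beta_m^{-1}$. Since $e_1a=e_1$, we have $F(e_1,x)=f(e_1)$ for all $x$. For $x=x_{j,m}$ it follows that
\[
f(e_1'a^{-x})=F(e_1',x)=F(e_1,x)\,a^{\omega_x(b_1)}=f(e_1)\,a^{-\omega_x(\beta_m)},
\]
which is (E2). So the $\beta_m$ come from an exceptional element $\beta$. The group $H$ is generated by $a$ and the $B_j^{a^{x_{j,m}}\beta_m}$, that is, $H=S_m(\beta,1)$.
\end{proof}

\section{Standard subgroups acting on the tree}\label{sec:standard}

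Throughout this section $(\beta,k)$ is admissible, $n>n_0$ and $S_n=S_n(\beta,k)$. The commutator calculations in the first proof adapt those of \cite{Sunic} and \cite[Section 3]{FG}.

\begin{prop}\label{prop:pquot}
Every proper quotient of $G_n$ is a finite $p$-group. In particular, $\bar S_n$ is dense in $G_n$.
\end{prop}
\begin{proof}
Let $1\neq N\trianglelefteq G_n$, and suppose that $N$ moves a vertex of level $l$. It suffices to find $l'$ and a normal subgroup $L$ of $p$-power index in $G_{n+l'}$ with $L^{X^{l'}}\leq N$.

\medskip\noindent\emph{The case $p$ odd.}
Let $x=x_{j,n}$ and $b,d\in B_j$, with $\omega_{n,-x}(d)=1$. The sections of $b$ are trivial outside $\{0,-x\}$, and those of $d^{a^x}$ outside $\{0,x\}$. So $[b,d^{a^x}]$ is rigid at $0$, with section $[b,a]$. Hence $(G_{n+1}')^X\leq G_n'$.

Moreover, $[b,a^{-x}]|_0=b^{-1}$ and $[d,a^x]|_{-x}=a^{-1}$, so the normal subgroup $G_n'$ projects onto $G_{n+1}$. It follows that $\gamma_3(G_{n+1})^X\leq G_n''$. The same holds at all later levels, so Lemma \ref{lem:comm} gives
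\[
N\geq(G_{n+l}'')^{X^l}\geq\gamma_3(G_{n+l+1})^{X^{l+1}}.
\]

\medskip\noindent\emph{The case $p=2$.}
Let $J_n$ be the normal closure in $G_n$ of the elements $[a,d]=(ad)^2$ with $d\in\ker\omega_{n-1}$. If $d\neq\beta$, then (S2) applied to $d\beta$ gives $m\geq n$ with $\omega_m(d)=0$, so $ad$ has $2$-power order by Lemma \ref{lem:order}. In particular, $J_n$ is generated by elements of $2$-power order.

In $G_n/J_n$ the image of $\ker\omega_{n-1}$ is central. The quotient by this image is generated by $a$ and any $d\notin\ker\omega_{n-1}$, and we may take $d\neq\beta$. Hence $G_n/J_n$ is a finite $2$-group, and therefore so is $G_n/J_n'$.

We claim that $J_{n+1}^X\leq J_n$. Let $d\in\ker\omega_n$, so that $d=(d,1)$. If some $b\in\ker\omega_{n-1}$ has $\omega_n(b)=1$, then $J_n$ contains $[a,b]=(ab,ba)$ and hence $[[a,b],d]=([a,d]^b,1)$. Otherwise $\ker\omega_{n-1}=\ker\omega_n$. Then $J_n$ contains $[a,d]=(d,d)$ and hence $[\beta^a,[a,d]]=([a,d],1)$. The claim follows on taking normal closures. Lemma \ref{lem:comm} now gives $N\geq(J_{n+l}')^{X^l}$.
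\end{proof}

\begin{prop}\label{prop:saturated}
Let $P=(\bar S_n)_0$. Then $\bar S_n=P\up$.
\end{prop}
\begin{proof}
Since $a\in\bar S_n$, we have $\bar S_n\leq P\up$. We will find $t$ such that
\begin{equation}\label{eq:branching}
\bigl(P\cap\gamma_t(G_{n+1})\bigr)^X\leq\bar S_n.
\end{equation}
This suffices. Indeed, given $g\in P\up$, $p$-density provides $s\in\bar S_n$ with $gs^{-1}\in\gamma_t(G_{n+1})^X$, and $gs^{-1}$ also lies in $P\up$. Write $c=c_n$, so that $P=\bar S_{n+1}^{\,c}$.

\medskip\noindent\emph{The case $p$ odd.}
The group $P$ is generated by $a^c$ and the subgroups $D_j=(B_j^{u_{j,n+1}})^c$. By \eqref{eq:sections} at level $n+1$, the $D_j$ commute with one another in $G_{n+1}$. So $P'$ is the normal closure in $P$ of the elements $[d,a^c]$ with $d\in\bigcup_jD_j$.

Let $d\in D_j$ and $x=x_{j,n}$. By \eqref{eq:sections}, $\bar S_n$ contains an element of $\St(1)$ with section $d$ at $x$ and trivial sections outside $\{0,x\}$. Conjugating by $a^x$, it also contains one with section $a^c$ at $x$ and trivial sections outside $\{x,2x\}$. Their commutator is rigid at $x$, with section $[d,a^c]$. Hence $(P')^X\leq\bar S_n$.

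The group $P/P'$ has order at most $|A|\,|B|$ and maps onto $G_{n+1}/G_{n+1}'\cong A\times B$. Thus $P'=P\cap G_{n+1}'$, and \eqref{eq:branching} holds with $t=2$.

\medskip\noindent\emph{The case $p=2$.}
Let $\theta$ be the endomorphism of $A*B$ that fixes $a$ and conjugates $B$ by $(a\beta)^k$ (compare \cite[Section 4]{FG}). For $g\in\Gamma_m$ with $m\geq n$, the elements $g$ and $\theta(g)$ act in the same way on $X$. Moreover,
\begin{equation}\label{eq:theta}
\theta(g)|_{x+k}=\theta(g|_x)^c\qquad(x\in X),
\end{equation}
since by \eqref{eq:sections} this holds on generators. By induction on $l$, if $g$ fixes level $l$ then so does $\theta(g)$. So $\theta$ induces an endomorphism of each $G_m$, with image $\bar S_m$.

Choose $t$ with $K:=\gamma_t(G_{n+1})\leq J_{n+1}$. Then $K^X\leq G_n$, and \eqref{eq:theta} gives $(\theta(K)^c)^X\leq\bar S_n$. By $p$-density, $\theta$ induces a surjective endomorphism of the finite $2$-group $G_{n+1}/K$, which is therefore bijective. Hence $\theta(K)=\bar S_{n+1}\cap K$ and $\theta(K)^c=P\cap K$.
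\end{proof}

\section{The maximal subgroups of infinite index}\label{sec:class}

We can now prove a more precise form of the main theorem.

\begin{thm}\label{thm:precise}
Let $n>n_0$. The subgroups $\bar S_n(\beta,k)$, with $(\beta,k)$ admissible and $2k+1$ prime, are representatives for the conjugacy classes of maximal subgroups of infinite index in $G_n$.
\end{thm}

For odd $p$ we have $2k+1=3$, so there is one representative for each exceptional element. Theorem \ref{thm:main} follows by applying Proposition \ref{prop:bijection} $n$ times. This also shows that the corresponding maximal subgroups of $G$ are the conjugates of
\[
\{g\in G : g|_v\in\bar S_n(\beta,k)\text{ for all }v\in X^n\}.
\]

\begin{lem}\label{lem:over}
Let $n>n_0$ and let $K$ be a finitely generated subgroup with $\bar S_n(\beta,k)<K<G_n$. Then some projection of $K$ is conjugate to some $\bar S_m(\beta,k')$, where $2k'+1$ is a proper divisor of $2k+1$.
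\end{lem}
\begin{proof}
Put $S=S_n(\beta,k)$ and write $K=\bar H$, with $H\leq\Gamma_n$ finitely generated and containing $S$. By Propositions \ref{prop:pquot} and \ref{prop:proper}, all projections of $K$ are proper. So for long $v$, Theorem \ref{thm:core} shows that $H_v$ is conjugate to some $S_m(\beta',k')$. It contains $S_v$, which is conjugate to $S_m(\beta,k)$. By Lemma \ref{lem:standard}(ii), $\beta'=\beta$ and $2k'+1$ divides $2k+1$; and if $k'=k$, then $H_v=S_v$.

It remains to see that $K_v=\bar S_v$ would imply $K=\bar S$. If $|v|=1$, then $K\leq(K_0)\up=(\bar S_0)\up=\bar S$, by Proposition \ref{prop:saturated} and because $a\in\bar S\leq K$. (Here $\bar S_0$ denotes the projection of $\bar S$ at $0$.) The general case follows by induction on $|v|$, using Lemma \ref{lem:standard}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
Each $\bar S_n(\beta,k)$ is dense, by Proposition \ref{prop:pquot}. It is proper, by Lemmas \ref{lem:kernel}(ii) and \ref{lem:standard}(i). By Lemmas \ref{lem:kernel}(ii) and \ref{lem:standard}(ii), distinct admissible pairs give non-conjugate subgroups of $G_n$. If $2k+1$ is prime, Lemma \ref{lem:over} shows that $\bar S_n(\beta,k)$ is maximal. If not, Lemma \ref{lem:standard}(iii) shows that it is not maximal.

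Now let $M<G_n$ be maximal of infinite index. By Proposition \ref{prop:bijection}, all its projections are maximal of infinite index. Since $M$ contains a finitely generated $p$-dense subgroup, Theorem \ref{thm:core} shows that some $M_v$ contains a conjugate $S$ of some $\bar S_m(\beta,k)$. Choose $v$ and $(\beta,k)$ with $k$ as small as possible.

By Lemma \ref{lem:over}, $\langle S,g\rangle=S$ for every $g\in M_v$. So $M_v=S$, and $2k+1$ is prime. The maximal subgroups $M$ and $\bar S_n(\beta,k)$ now have conjugate projections at $v$. By Proposition \ref{prop:bijection}, they are conjugate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(i) Suppose that $\beta$ is exceptional and let $b$ be its $B_1$-component. By Lemma \ref{lem:exc}, $s_n:=\sum_{x\neq0}\omega_{n,x}(b)\neq0$ for all $n\geq n_0$. If $g\in G_n$ has image $a^ib$ in $A\times B$, with $i\neq0$, then $g^p$ fixes $X$ and its sections have image $a^{s_n}b$. So $ab$ has infinite order in $G_{n_0}$, and $G$ is not torsion. Conversely, if $p=2$ and $G$ is not torsion, then there is an exceptional element. This is Grigorchuk's torsion argument, and is the case $r=1$ of Lemma \ref{lem:multi}(ii) below.

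(ii) For odd $p$, the set $\{x:\omega_{n,x}\neq0\}=\{1\}$ is not symmetric, so by Lemma \ref{lem:exc} there is no exceptional element. Let $p=2$ and $\deg f\geq2$. If $\beta$ is exceptional, then so is $\rho(\beta)$, whence $\rho(\beta)=\beta$. Conversely, a non-trivial fixed point of $\rho$ is exceptional by (S2). Such a fixed point exists exactly when $f(1)=0$.

(iii) If $\omega_{n,x}$ does not depend on $n$, then by (E1) and Lemma \ref{lem:exc} neither does $x_{j,n}$. But then the right-hand side of (E2) is non-zero and alternates in sign.

(iv) Let $G=\langle a,b,d\rangle$, where $b$ and $d$ fix the first level and their non-trivial sections are
\[
b|_0=b^{-1},\quad b|_{-1}=a^{-1},\qquad d|_0=d^{-1},\quad d|_1=a.
\]
This is the spinal group with $B=\langle b,d\rangle$ of order $p^2$ whose only non-zero values on $b$ and $d$ are $\omega_{n,-1}(b)=-(-1)^n$ and $\omega_{n,1}(d)=(-1)^n$. Lemma \ref{lem:exc} and (E1) force $B_1=\langle b\rangle$, $B_2=\langle d\rangle$, $x_{1,n}=1$ and $x_{2,n}=-1$. Then (E2) holds exactly for $\beta=bd$. So the maximal subgroups of infinite index are the conjugates of $\langle a,\,b^{abd},\,d^{a^{-1}bd}\rangle$. The proof of Proposition \ref{prop:pquot} shows that $(G')^X\leq G'$, so $G$ is branch.
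\end{proof}

\section{Non-normal maximal subgroups in \texorpdfstring{$p$}{p}-groups}\label{sec:passman}

We now allow several spines, and alphabets that vary with the level. The examples were found by looking for cores that reproduce themselves, but their verification does not use Section \ref{sec:core}.

\subsection{Groups with several spines}
Let $X_n$ be non-trivial finite $\FF_p$-vector spaces. Let $A_n=\{a^\alpha:\alpha\in X_n\}$ act on $X_n$ by translations, with trivial sections. Put $\Gamma_n=A_n*B_1*\dots*B_r$, where the $B_j$ are finite elementary abelian $p$-groups that fix $X_n$.

For each $j$ and $n$ there is a \emph{spine letter} $\xi_{j,n}\in X_n$. Taking sections at $\xi_{j,n}$ maps $B_j$ isomorphically onto a factor $B_{j'}$ of $\Gamma_{n+1}$, and $j\mapsto j'$ is a permutation. Taking sections at any other letter maps $B_j$ homomorphically to $A_{n+1}$. As before, $G_n$ is the image of $\Gamma_n$ in the automorphism group of the resulting tree. We assume that
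\begin{itemize}
\item[(M1)] each $B_j$ embeds in each $G_n$, and the sections of $\Gamma_n$ generate $\Gamma_{n+1}$;
\item[(M2)] for infinitely many $n$, the letters $\xi_{1,n},\dots,\xi_{r,n}$ are distinct.
\end{itemize}
Then $\Gamma_n$ projects onto $\Gamma_{n+l}$ at every vertex of level $l$, and is level-transitive.

\begin{lem}\label{lem:multi}\hfill
\begin{enumerate}
\item The first assertion of Lemma \ref{lem:kernel} and its consequence {\rm(ii)} remain true.
\item Suppose that $G_0$ is not a $p$-group. Then for all large $m$ there are non-zero vectors $\alpha_m\in X_m$ and elements $b_{j,m}\in B_j$ such that
\[
b_{j',m+1}=b_{j,m}|_{\xi_{j,m}},\qquad a^{\alpha_{m+1}}=\prod_{j=1}^r\prod_{i=1}^{p-1}b_{j,m}|_{\xi_{j,m}+i\alpha_m}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let the \emph{length} of $g\in\Gamma_m$ be the number of syllables from $B_1,\dots,B_r$ in its normal form. Each such syllable contributes to the length of at most one first-level section. So the lengths of these sections add up to at most the length of $g$.

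Consider a sequence $g_m\in\Gamma_m$ of constant length, in which $g_m$ fixes $X_m$ and $g_{m+1}$ is a first-level section of $g_m$. Every $B_j$-syllable of $g_m$ is then evaluated at its spine letter, so $g_{m+1}$ has no syllable in $A_{m+1}$. All syllables of $g_{m+1}$ are therefore evaluated at one and the same letter, and likewise at all later levels. By (M2), they belong to a single factor. Thus
\begin{equation}\label{eq:chain}
g_m\in B_1\cup\dots\cup B_r\quad\text{for all large }m.
\end{equation}

(i) Suppose that $g$ acts trivially but has non-trivial sections at every level. K\H{o}nig's lemma gives an infinite chain of non-trivial sections. Their length is eventually constant, and \eqref{eq:chain} contradicts (M1). The consequence follows as before.

(ii) Call $g\in\Gamma_m$ \emph{bad} if its order in $G_m$ is not a power of $p$, and let $l$ be the least length of a bad element at any level. Let $g_m$ be bad of length $l$, acting on $X_m$ as translation by $\alpha_m$. Let $o\in\{1,p\}$ be the order of $\alpha_m$. Some section $g_{m+1}=g_m^o|_x$ is bad. It is a product of the sections of $g_m$ over the coset $x+\langle\alpha_m\rangle$. So it has length $l$, and every $B_j$-syllable of $g_m$ contributes its section at the spine letter. We continue in this way.

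If some $\alpha_m=0$, then $g_{m+1}$ has no syllable in $A_{m+1}$, so all later $\alpha_m$ vanish too. Then \eqref{eq:chain} contradicts badness. Hence $\alpha_m\neq0$ for all $m$, and each $B_j$-syllable of $g_m$ contributes to $g_{m+1}$ exactly its sections over $\xi_{j,m}+\langle\alpha_m\rangle$. Take $b_{j,m}$ to be the image of $g_m$ in $B_j$.
\end{proof}

In each of the next two subsections we define a periodic system satisfying (M1) and (M2), and a periodic sequence of subgroups $H^{(n)}\leq\Gamma_n$. Each $H^{(n)}$ is generated by $A_n$ and one conjugate of each remaining generator. We check that
\begin{itemize}
\item[(a)] $G_0$ is a $p$-group;
\item[(b)] the first-level sections of the generators of $H^{(n)}$ all lie in a single conjugate of $H^{(n+1)}$.
\end{itemize}

\subsection{The prime 2}
Let $X_n=\FF_2$ and $\Gamma_n=\langle a\rangle*\langle b\rangle*\langle c\rangle$, with $a,b,c$ of order $2$. Let $H^{(n)}=\langle a,b^{u_n},c^{v_n}\rangle$. The recursion and the words $u_n,v_n$ are given in the following table, which also lists the non-trivial sections computed from \eqref{eq:conj}.
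\[
\begin{array}{c|cc|cc|l|l|c}
n\bmod4 & b & c & u_n & v_n & \text{sections of }b^{u_n} & \text{sections of }c^{v_n} & h_n\\\hline
0 & (b,1) & (a,c) & acb & acb & b^{c} & a^{c},\ c^{ab} & c\\
1 & (b,1) & (c,a) & 1 & abc & b & a^{bc},\ c^{a} & bc\\
2 & (b,a) & (a,c) & cb & acb & a^{ca},\ b^{ab} & a^{ca},\ c^{ab} & ca\\
3 & (b,a) & (c,1) & abac & abac & a^{b},\ b^{ac} & c^{ac} & b
\end{array}
\]
Condition (M1) is clear, and the spine letters differ at even levels. In row $n$, the listed sections are the conjugates by $h_n$ of the three generators of $H^{(n+1)}$. This proves (b).

Suppose that (a) fails, and apply Lemma \ref{lem:multi}(ii). The elements it provides do not depend on $m$; call them $b^i$ and $c^j$. For $m\equiv0,2,3\pmod4$ we get $\alpha_{m+1}=j$, $i+j$ and $i$ respectively. These cannot all be non-zero in $\FF_2$, so (a) holds.

\subsection{Odd primes}
Let $X_n=\FF_p$ for even $n$, with $a=a^1$. For odd $n$, let $X_n$ be a two-dimensional space with basis $\kappa,\mu$. Let $B_1=\langle b\rangle\times\langle c\rangle$, $B_2=\langle s\rangle$ and $B_3=\langle t\rangle$, with all four generators of order $p$. We list the non-trivial sections in the form ``letter: section'', with the spine letter first.
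\[
\begin{array}{c|l|l}
 & n\text{ even} & n\text{ odd}\\\hline
b & 0:b,\quad -1:a^{\mu} & 0:b,\quad\kappa:a\\
c & 0:c,\quad 1:a^{\kappa} & 0:c\\
s & 0:s,\quad 1:a^{\mu-3\kappa} & \mu-\kappa:t\\
t & 1:t,\quad 0:a^{\mu-\kappa} & 2\kappa:s^{-1},\quad\kappa:a
\end{array}
\]
Condition (M1) is clear, and the three spine letters are distinct at odd levels. Put
\[
z=bcts,\qquad u=a^{\kappa}\,t\,a^{\mu-3\kappa}s^{-1}a^{\kappa-\mu}(bc)^{-1},\qquad v=a^{\mu}s^{-1}a^{\kappa-\mu}(bc)^{-1},
\]
and define
\[
H^{(n)}=\begin{cases}
\langle A_n,\ b^{az},\ c^{a^{-1}z},\ s^{a^{-1}z},\ t^{z}\rangle & \text{for $n$ even},\\
\langle A_n,\ b^{u},\ t^{u},\ c^{v},\ s^{v}\rangle & \text{for $n$ odd}.
\end{cases}
\]

At an even level,
\[
z|_0=bc\,a^{\mu-\kappa}s,\qquad z|_1=a^{\kappa}\,t\,a^{\mu-3\kappa}=u\,z|_0,\qquad z|_{-1}=a^{\mu}=v\,z|_0.
\]
By \eqref{eq:conj}, the non-trivial sections of the generators of $H^{(n)}$ are $b^{z|_1}$, $t^{z|_1}$, $c^{z|_{-1}}$, $s^{z|_{-1}}$ and elements of $A_{n+1}^{z|_0}$. These all lie in $(H^{(n+1)})^{z|_0}$.

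At an odd level,
\[
u|_x=t|_{x+\kappa}\,(s|_{x+\mu-2\kappa})^{-1}\,((bc)|_{x-\kappa})^{-1},\qquad v|_x=(s|_{x+\mu})^{-1}\,((bc)|_{x+\kappa})^{-1}.
\]
Hence
\[
u|_0=a,\qquad u|_{\kappa}=z^{-1},\qquad u|_{2\kappa}=a^{-1},\qquad v|_0=a^{-1},\qquad v|_{\mu-\kappa}=1.
\]
So the non-trivial sections of the generators of $H^{(n)}$ are $b^{a}$, $a^{z^{-1}}$, $(s^{-1})^{a^{-1}}$, $c^{a^{-1}}$ and $t$. These all lie in $(H^{(n+1)})^{z^{-1}}$. This proves (b).

Suppose that (a) fails, and apply Lemma \ref{lem:multi}(ii). At a large even level $m$, let $(e_b,e_c,e_s,e_t)$ be the exponents of the elements it provides. Then
\[
\alpha_{m+1}=(e_b+e_s+e_t)\mu+(e_c-3e_s-e_t)\kappa.
\]
Next, $\alpha_{m+2}=e_b+e_t$ if $\alpha_{m+1}\in\langle\kappa\rangle$, and $\alpha_{m+2}=0$ otherwise. So $e_b+e_s+e_t=0$ and $e_b+e_t\neq0$.

At level $m+2$ the exponents are $(e_b,e_c,-e_t,e_s)$, and the same conditions read $e_b+e_s-e_t=0$ and $e_b+e_s\neq0$. Adding the two equalities gives $2(e_b+e_s)=0$. This contradiction proves (a).

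\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:passman}]
By (a), $G_0$ is a finitely generated $p$-group. Let $H=H^{(0)}$. In both constructions, killing all generators except $a$ and $b$ maps $H$ onto $\langle a,b^{ab}\rangle\leq\langle a\rangle*\langle b\rangle$. By normal forms this subgroup does not contain $b$, so $H\neq\Gamma_0$.

By (b), the projection of $H$ at any vertex of level $m$ lies in a conjugate of $H^{(m)}$. It is therefore proper in $\Gamma_m$ whenever $m$ is a multiple of the period. If $\bar H=G_0$, then Lemma \ref{lem:multi}(i) would make all deep projections of $H$ equal to $\Gamma_m$. Hence $\bar H\neq G_0$.

Let $M$ be a maximal subgroup of $G_0$ containing $\bar H$. Since $M$ contains a conjugate of every generator of $G_0$, it is not normal. Maximal subgroups of finite $p$-groups are normal, so $M$ has infinite index.

It remains to show that $G_0$ is branch. We first check that Lemma \ref{lem:pairs} still holds. As in its proof, we need only consider distinct letters $x,y\in X_n$ and the associated surjections $\pi,\pi'\colon G_{n+1}\to Q$. Moving a spine letter to $x$ by conjugation shows that $\pi(B_j)\leq\pi'(A_{n+1})$ for every $j$. So $Q$ is generated by $\pi(A_{n+1})$ and $\pi'(A_{n+1})$. For $p=2$, it is a torsion quotient of the infinite dihedral group, hence finite.

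For odd $p$, there is a letter $\eta\neq0$ and a set of generators whose sections are trivial outside $\{0,\eta\}$ and whose sections at $\eta$ generate $A_{n+1}$. Indeed, take $\eta=1$ and $\{c,s\}$ at even levels, and $\eta=\kappa$ and $\{b\}$ at odd levels. Moving $\eta$ to $x$ shows that $\pi(A_{n+1})=1$ unless $y-x=-\eta$. In the same way, $\pi'(A_{n+1})=1$ unless $x-y=-\eta$. These two equalities cannot both hold, so $Q$ is finite.

By Lemma \ref{lem:subdirect}, for each level $l\geq1$ there are an integer $i$ and a finite index normal subgroup $U$ of $G_l$ such that $G_0$ contains a copy of $\gamma_i(U)$ rigid at each vertex of level $l$. The group $G_l/\gamma_i(U)$ is finitely generated, virtually nilpotent and torsion, hence finite. So $G_0$ is branch.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKT} T.~Alexoudas, B.~Klopsch and A.~Thillaisundaram, \emph{Maximal subgroups of multi-edge spinal groups}, Groups Geom. Dyn. 10 (2016), 619--648.

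\bibitem{BGS} L.~Bartholdi, R.~I.~Grigorchuk and Z.~\v{S}uni\'k, \emph{Branch groups}, in: Handbook of Algebra, Vol.~3, North-Holland, 2003, 989--1112.

\bibitem{Bon} I.~V.~Bondarenko, \emph{Finite generation of iterated wreath products}, Arch. Math. 95 (2010), 301--308.

\bibitem{BHMS} M.~R.~Bridson, J.~Howie, C.~F.~Miller III and H.~Short, \emph{On the finite presentation of subdirect products and the nature of residually free groups}, Amer. J. Math. 135 (2013), 891--933.

\bibitem{FraThesis} D.~Francoeur, \emph{On maximal subgroups and other aspects of branch groups}, PhD thesis, University of Geneva, 2019.

\bibitem{Fra20} D.~Francoeur, \emph{On maximal subgroups of infinite index in branch and weakly branch groups}, J. Algebra 560 (2020), 818--851.

\bibitem{FG} D.~Francoeur and A.~Garrido, \emph{Maximal subgroups of groups of intermediate growth}, Adv. Math. 340 (2018), 1067--1107; arXiv:1611.01216.

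\bibitem{FT} D.~Francoeur and A.~Thillaisundaram, \emph{Maximal subgroups of non-torsion Grigorchuk--Gupta--Sidki groups}, Canad. Math. Bull. 65 (2022), 825--844.

\bibitem{GP} M.~E.~Garciarena and J.~M.~Petschick, \emph{Maximal subgroups in torsion branch groups}, arXiv:2410.06783.

\bibitem{Gri84} R.~I.~Grigorchuk, \emph{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984), 939--985.

\bibitem{Gri00} R.~I.~Grigorchuk, \emph{Just infinite branch groups}, in: New Horizons in pro-$p$ Groups, Progr. Math. 184, Birkh\"auser, 2000, 121--179.

\bibitem{Kou} E.~I.~Khukhro and V.~D.~Mazurov (eds.), \emph{Unsolved problems in group theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem{KT} B.~Klopsch and A.~Thillaisundaram, \emph{Maximal subgroups and irreducible representations of generalized multi-edge spinal groups}, Proc. Edinb. Math. Soc. 61 (2018), 673--703.

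\bibitem{MS} G.~A.~Margulis and G.~A.~Soifer, \emph{Maximal subgroups of infinite index in finitely generated linear groups}, J. Algebra 69 (1981), 1--23.

\bibitem{Per00} E.~L.~Pervova, \emph{Everywhere dense subgroups of a group of tree automorphisms}, Tr. Mat. Inst. Steklova 231 (2000), 356--367.

\bibitem{Per05} E.~L.~Pervova, \emph{Maximal subgroups of some non locally finite $p$-groups}, Internat. J. Algebra Comput. 15 (2005), 1129--1150.

\bibitem{Pet} J.~M.~Petschick, \emph{Branch groups with many maximal subgroups}, arXiv:2509.09280.

\bibitem{RT} K.~Rajeev and A.~Thillaisundaram, \emph{The Basilica group of the Grigorchuk--Erschler group}, arXiv:2607.29449.

\bibitem{Serre} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\bibitem{Sta} J.~R.~Stallings, \emph{Topology of finite graphs}, Invent. Math. 71 (1983), 551--565.

\bibitem{Sunic} Z.~\v{S}uni\'c, \emph{Hausdorff dimension in a family of self-similar groups}, Geom. Dedicata 124 (2007), 213--236.

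\end{thebibliography}

\end{document}
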